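\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\sT}{\mathsf T}
\newcommand{\tX}{\widetilde X}

\title[The $p$-adic Gross--Prasad problem for $U(1)$]{The $p$-adic Gross--Prasad problem for $U(1)$ and $L$-functions of CM fields at supersingular primes}
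\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a CM extension with $[F:\Q]=d$, and suppose that none of the $s$ primes of $F$ above $p$ splits in $E$. We determine the $p$-adic completion of the Weil representation of $U(1)$: it is a sum of $2^{d-s}$ copies of the regular representation. So the dichotomy of the classical restriction problem disappears, and multiplicity one fails as soon as $d>s$.

As an application we construct bounded anticyclotomic measures that interpolate square roots of central Hecke $L$-values of $E$, for all CM types and all weights at once. We also prove that a positive proportion of the central values of weight one in the anticyclotomic $\Z_p^d$-tower are non-zero.

The proof rests on a volume formula for a moment map on the universal cover of a supersingular $p$-divisible group.
\end{abstract}

\maketitle

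\section{Introduction}

Let $F$ be a totally real field of degree $d$, let $E$ be a CM quadratic extension of $F$, and let $T$ be the $\Q$-torus of elements of $E$ of norm one over $F$. The theta lifts of characters of $T$ are the most basic non-tempered automorphic representations. On $Sp_4$ and its inner forms they are the representations of $\theta_{10}$ type [HPS]. Gurevich and Szpruch [GS] studied the Gross--Prasad problem for the corresponding packets by moving it, through a see-saw, to the side of the torus. In this paper we solve the restriction problem for the Weil representation of $T$ with $p$-adic coefficients, and we interpolate the corresponding global periods.

We fix a prime $p$, possibly $2$, and an isomorphism $\C\simeq\C_p$. We assume that {\sl no prime of $F$ above $p$ splits in $E$.} Ramification is allowed, both in $F$ and in $E/F$. Let $s$ be the number of primes of $F$ above $p$, and put
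$$r=2^{d-s},\qquad T_p=T(\Q_p).$$
The group $T_p$ is compact of dimension $d$. Every quadratic extension of $p$-adic fields occurs as $E_p/F_p$ with $s=1$.

\subsection{Construction of the representation}
Let $A$ be a polarized abelian variety with complex multiplication by $E$. The theta functions on $A$ that are integral at $p$ form a lattice in the smooth Weil representation of $T_p$. The lattice comes from the theory of Mumford [Mu], which Shin [Sh] has developed over a general base, including characteristic $p$. Its completion is a unitary Banach representation $\Omega$ of $T_p$ over $\C_p$.

The space $\Omega$ depends only on the reduction of $A$ modulo $p$, up to isogeny. This reduction is supersingular, and it lifts to an abelian variety $A_\Phi$ of each of the $2^d$ CM types $\Phi$. As a result, $\Omega$ contains the classical Weil representations of all the skew-Hermitian lines $W_\Phi=H_1(A_\Phi(\C),\Q)$, in all weights.

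\subsection{The restriction problem}
The decomposition of the smooth Weil representation of $T_p$ is the Fourier--Jacobi case $U(1)\times U(1)$ of the local conjecture of [GGP]. Every character occurs at most once, and root numbers decide which characters occur ([Ro], [HKS]). The answer for $\Omega$ is different.

\begin{Thm}\label{main:local}
There is an isomorphism of Banach representations of $T_p$
$$\Omega\simeq C(T_p,\C_p)^{\oplus r},\qquad r=2^{d-s}.$$
In particular $\dim\Hom_{T_p}(\chi,\Omega)=2^{d-s}$ for every continuous character $\chi:T_p\to\C_p^\times$.
\end{Thm}

The proof explains the number $r$. We show that the invariants of a small open subgroup in $\Omega$ have the same dimension as its invariants in all the $2^d$ smooth Weil representations together. This comes down to a B\'ezout formula, Theorem \ref{volume}, for a system of $d$ quadratic equations whose branches are indexed by the CM types.

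\subsection{The global periods}
Let $\mu$ be a conjugate symplectic character, that is, a unitary Hecke character of $E$ whose restriction to $\A_F^\times$ is the quadratic character of $E/F$. Its infinity type determines a CM type $\Phi(\mu)$. The $p$-adic avatar of $\mu/\mu_0$, for a fixed $\mu_0$, is a continuous character $\chi_\mu$ of the profinite group $T(\Q)\backslash T(\A_f)$. The {\sl tame type} of $\mu$ is the restriction of $\chi_\mu$ to the maximal compact subgroup $K^p$ of $T(\A_f^p)$.

We call $\mu$ {\sl locally admissible} if the Weil representation of $W_{\Phi(\mu)}$, split by means of $\mu$, has a non-zero invariant vector at every non-split place of $F$. Let $L^{(p)}(s,\mu)$ be the Hecke $L$-function without its factors at $p$ and $\infty$.

\begin{Thm}\label{main:global}
There exist
\begin{itemize}
\item for each tame type $\kappa$, a bounded $\C_p^r$-valued measure $L_{p,\kappa}$ on $T(\Q)\backslash T(\A_f)$,
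\item for each locally admissible $\mu$, a non-zero vector $\delta(\mu)\in\C_p^r$ that depends only on $\mu_\infty$ and $\mu_p$,
\item elements $t_\kappa$ and $t_\Phi$ of $T(\A_f^p)$,
\end{itemize}
such that for every locally admissible $\mu$, of tame type $\kappa$ and CM type $\Phi$,
$$\Bigl(\delta(\mu)\cdot\int\chi_\mu\,dL_{p,\kappa}\Bigr)^2=\chi_\mu(t_\Phi t_\kappa)\,L^{(p)}(\tfrac12,\mu).$$
\end{Thm}

If $p$ splits completely in $F$, then $r=1$ and $L_{p,\kappa}$ is a single bounded measure. By the root number criterion of [Ro] and [HKS], a locally admissible $\mu$ has root number $+1$, and every $\mu$ of root number $+1$ is locally admissible for a suitable choice of the polarized variety $A$.

Theorem \ref{main:local} also has a consequence in which nothing $p$-adic is visible. We say that $\mu$ has {\sl weight one} if $\mu_v(z)=(z/|z|)^{\pm1}$ for all $v\mid\infty$. Let $T^{(m)}\subset T_p$ be the congruence subgroups defined in Section \ref{sec:moment}.

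\begin{Thm}\label{main:nonvanishing}
Let $\mu$ be any conjugate symplectic character of weight one. There is a constant $a>0$ such that for all large $m$ one has
$$L(\tfrac12,\mu\chi_E)\ne0,\qquad \chi_E(x)=\chi(x/\bar x),$$
for a proportion at least $a$ of the characters $\chi$ of $T(\Q)\backslash T(\A_f)/K^pT^{(m)}$.
\end{Thm}

Let us compare these statements with earlier work. Katz [Ka1] constructed the $p$-adic $L$-function of $E$ under the opposite assumption, that all primes above $p$ split. For $F=\Q$ and $p$ inert, Rubin [Ru] defined a bounded anticyclotomic $p$-adic $L$-function using elliptic units. The conjecture on local units that underlies his theory was proved by Burungale, Kobayashi and Ota [BKO]. The theory has been extended to ramified primes in [BKNO1], [BKNO2], and to the prime $2$ in [BK]. These results concern rank two representations of the Galois group of $\Q_p$. Another approach for $F=\Q$ is due to Andreatta and Iovita [AI].

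For general totally imaginary fields and unramified $p$, Kings and Sprang [KS] have recently interpolated the critical values by a Fourier theory on the generic fibre of a $p$-divisible group. Theorem \ref{main:global} is confined to central values. On the other hand it gives bounded measures and square roots, allows any ramification, and uses one measure for all CM types. The expression of central values as theta periods is due to Yang [Y], and integral theta functions were applied to these values by Finis [Fi] for $F=\Q$. In the tower attached to a single prime of degree one, non-vanishing for almost all twists of root number $+1$ is proved in [BHTY]. Theorem \ref{main:nonvanishing} has no condition on the degrees.

\begin{Remark}
The vector $\delta(\mu)$ is a local period, like the constant $\delta_\chi$ in Rubin's formula. It consists of the coordinates of a classical vector under the isomorphism of Theorem \ref{main:local}, and it absorbs the CM periods and the $\Gamma$-factors. We do not give a closed formula for it. The force of Theorem \ref{main:global} is that the same vectors serve for all tame types.
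\end{Remark}

\begin{Remark}
Let $s=1$. The first cohomology of a generic symplectic Galois representation of rank two over $F_p$ is a quadratic space of dimension $2d$, and $r=2^{d-1}$ is the dimension of its half-spin representations. This suggests that for $d>1$ spinors take the place of the signed lines of [BKNO1]. We prove nothing about Galois cohomology here.
\end{Remark}

Section 2 collects the classical facts that we use, and Section 3 constructs $\Omega$. The volume formula is proved in Section 4 and the local theorem in Section 5. Section 6 applies it to the theta lifts from $U(1)$ to $U(n)$. Sections 7 and 8 contain the proofs of the two global theorems.

\section{CM abelian varieties and Weil representations}

\subsection{Main players}
Let $k=\overline{\mathbb F}_p$. Let $\cO\subset\C_p$ be the ring of integers of a finite extension of $W(k)[1/p]$, with uniformizer $\varpi$. We shall enlarge $\cO$ finitely many times. The valuation is normalized by $\val(p)=1$.

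For each CM type $\Phi\subset\Hom(E,\C)$ choose an abelian scheme $A_\Phi$ over $\cO$ with an action of $\cO_E$ of type $\Phi$. Fix one type $\Phi_0$ and write $A=A_{\Phi_0}$. Let $\lambda$ be a polarization of $A$ whose Rosati involution is the conjugation on $E$. Multiplying it by $4$, we assume that $\lambda/2$ is a polarization.

By the Shimura--Taniyama formula and our assumption on $p$, all the special fibres $A_{\Phi,k}$ are supersingular, and hence isogenous. By the Skolem--Noether theorem there are $E$-linear quasi-isogenies
$$f_\Phi:A_{\Phi,k}\to A_k.$$
The field $E$ is its own commutant in the endomorphism algebra of $A_{\Phi,k}$. So any two polarizations compatible with $E$ differ by a totally positive element of $F$. Therefore $f_\Phi^*\lambda$ lifts to a rational polarization $\lambda_\Phi$ of $A_\Phi$. Multiplying $f_\Phi$ by an integer, we assume that $\lambda_\Phi/2$ is a polarization. By Drinfeld's rigidity lemma ([Ka2], 1.1.3), $f_\Phi$ lifts uniquely to a quasi-isogeny over each ring $\cO/p^N$, and the lift respects the polarizations.

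The Riemann form $\langle\cdot,\cdot\rangle$ of $\lambda_\Phi$ makes $W_\Phi=H_1(A_\Phi(\C),\Q)$ a skew-Hermitian line over $E$. Its signs at the real places of $F$ determine $\Phi$ and are determined by it. The maps $f_\Phi$ identify all the spaces $W_\Phi\otimes\A_f^p$ isometrically. At a non-split place of $F$ there are exactly two classes of skew-Hermitian lines.

\begin{Lem}\label{signs}
As $\Phi$ runs over the CM types, each of the $2^s$ classes of skew-Hermitian lines over $E_p$ occurs as $W_{\Phi,p}$ exactly $r$ times.
\end{Lem}

\begin{proof}
Let $\Phi$ and $\Phi'$ differ in one embedding, which lies above the prime $\mathfrak p\mid p$. For another prime $\mathfrak q\mid p$, the quasi-isogeny $f_{\Phi'}^{-1}f_\Phi$ respects the Hodge filtrations of the $\mathfrak q$-divisible groups, because these are the same sums of eigenspaces for $E$. By Grothendieck--Messing theory it lifts to a quasi-isogeny of these groups over $\cO$. So $W_\Phi$ and $W_{\Phi'}$ are isometric at $\mathfrak q$. They are also isometric at the finite places away from $p$, and they differ at exactly one real place. By the product formula they differ at $\mathfrak p$. The lemma follows.
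\end{proof}

\subsection{The classical Weil representation}
Let $\psi$ be the standard character of $\Q\backslash\A$. The Heisenberg group of $W_\Phi$ acts on
$$\omega_\Phi=\omega_{\Phi,\infty}\otimes\omega^p\otimes\omega_{\Phi,p}$$
by operators with $U(w)U(w')=\psi(\frac12\langle w,w'\rangle)U(w+w')$. At infinity we take the Fock module of $T(\R)$-finite vectors, with its action of the Lie algebra. The factor $\omega^p$ does not depend on $\Phi$. Let $\Theta:\omega_\Phi\to\C$ be the theta distribution.

A conjugate symplectic character $\mu$ defines an action $\omega_\mu=\otimes\omega_{\mu,v}$ of $T(\A)$ on $\omega_\Phi$, see [Ku]. It satisfies
$$\omega_\mu(t)U(w)\omega_\mu(t)^{-1}=U(tw),\qquad \omega_{\mu\chi_E}=\chi\otimes\omega_\mu,$$
and $\Theta$ is invariant under $T(\Q)$. We need the following two theorems.

\begin{Thm}[{[Ro], [HKS]}]\label{dichotomy}
Let $v$ be a non-split place of $F$ and fix $\mu_v$. The direct sum of the Weil representations of the two skew-Hermitian lines over $E_v$ contains every smooth character of $E_v^1$ exactly once.
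\end{Thm}

At the real places this is elementary. It shows that there is a unique CM type $\Phi=\Phi(\mu)$ such that $\omega_{\Phi,\infty}$ has a non-zero vector fixed by $\omega_\mu(T(\R))$. This vector is the vacuum exactly when $\mu$ has weight one.

\begin{Thm}[{Rallis inner product formula, [Y]}]\label{rallis}
For $\phi=\otimes\phi_v\in\omega_\Phi$ put
$$P_\mu(\phi)=\int\limits_{T(\Q)\backslash T(\A)}\Theta(\omega_\mu(t)\phi)\,dt,\qquad
I_v=\int\limits_{E_v^1}(\omega_{\mu,v}(t)\phi_v,\phi_v)\,dt,$$
where the first measure has mass one. Let $S$ be a finite set of places that contains the infinite ones, and outside of which all the data are unramified. Then
$$|P_\mu(\phi)|^2=C_\Phi\,\frac{L^S(\frac12,\mu)}{L^S(1,\chi_{E/F})}\prod_{v\in S}I_v,$$
with a constant $C_\Phi>0$ that is independent of $\mu$, $\phi$ and $S$.
\end{Thm}

We fix a character $\mu_0$ of weight one with $\Phi(\mu_0)=\Phi_0$. We write $\rho^p$ and $\rho$ for the actions of $T(\A_f^p)$ on $\omega^p$ and of $T_p$ on $\omega_{\Phi_0,p}$ that it defines.

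Any $\mu$ is of the form $\mu_0\chi_E$ for a character $\chi$ of $T(\Q)\backslash T(\A)$. One has $\chi_\infty(t)=\prod_{\tau\in\Phi_0}\tau(t)^{k_\tau}$ with $k_\tau\in\Z$. We define the continuous character $\chi_\mu$ of $T(\Q)\backslash T(\A_f)$ by
$$\chi_\mu(t)=\chi_f(t)\prod_{\tau\in\Phi_0}\tau(t_p)^{k_\tau}.$$

\section{The $p$-adic Weil representation}

\subsection{Integral theta functions}
In this subsection $A$ may be any of the $A_\Phi$. Let $\mathcal P$ be the Poincar\'e bundle. The bundle $\cF=(1,\lambda/2)^*\mathcal P$ is symmetric, rigidified along the origin, and induces the polarization $\lambda$. Let $A^\natural$ be the universal vector extension of $A$. Define
$$\cV=\varinjlim_N H^0(A,[N]^*\cF),\qquad \cV^\natural=\varinjlim_N H^0(A^\natural,[N]^*\cF),$$
where the transition maps are pullbacks by multiplication maps. The terms of the first system are finite free $\cO$-modules whose formation commutes with base change. Each is a direct summand of the later ones.

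Since $[N]^*\cF=(1,N^2\lambda/2)^*\mathcal P$, both constructions are functorial, over any base, for quasi-isogenies that preserve $\lambda$. In particular $T(\Q)$ acts on them. Evaluation at the origin is an invariant functional.

Over $\C$ this is the classical theory of theta functions ([Mu]). The space $\cV\otimes\C$ is the product of the vacuum with $\omega^p\otimes\omega_{\Phi,p}$. The Appell--Humbert character of $\cF$ is trivial, so $H^0(A,[N]^*\cF)\otimes\C$ is the space of vectors fixed by $U(l)$ for all $l\in NH_1(A(\C),\widehat\Z)$.

The filtration of $\cV^\natural$ by the degree along the fibres of $A^\natural\to A$ has graded pieces $\mathrm{Sym}^j(\cO^d)\otimes\cV$, because $H^1(A,[N]^*\cF)=0$. Restriction to the maximal compact subgroup of $A^\natural(\C)$, which is $A(\C)$, therefore identifies $\cV^\natural\otimes\C$ with the space of all theta functions that are polynomial in $\bar z$. Thus
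$$\cV^\natural\otimes\C=\omega_\Phi.$$
Under this identification evaluation at the origin is $\Theta$, and the two actions of $T(\Q)$ agree.

The operators $U(w)$ for $w\in W_\Phi\otimes\A_f^p$ are defined over $\cO$ and are functorial. Indeed, $U(w)$ is the commutator of $[-1]^*$ with any element over $w/2$ of the theta group of level prime to $p$. The compact subgroups of this Heisenberg group have pro-order prime to $p$. So the proof of the Stone--von Neumann theorem in the lattice model ([MVW], Ch.~2) works over $\cO$. It gives
$$\cV=\cV^p\otimes_\cO V,\qquad \cV^\natural=\cV^p\otimes_\cO V^\natural,$$
compatibly with reduction modulo $p^N$. Here $\cV^p$ is the $\cO$-valued lattice model of $\omega^p$, and
$$V\otimes\C=\omega_{\Phi,p},\qquad V^\natural\otimes\C=\omega_{\Phi,\infty}\otimes\omega_{\Phi,p}.$$

Let $\Lambda\subset W_{\Phi,p}$ be the $p$-adic Tate module of $A$. Let $V_m\subset V$ be the submodule of vectors fixed by $U(p^m\Lambda)$. Then $V=\bigcup V_m$, and $H^0(A,[p^m]^*\cF)$ is a direct sum of copies of $V_m$, whose number is positive and independent of $m$.

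\subsection{The completion}
We return to $A=A_{\Phi_0}$, and attach an index $\Phi$ to the objects defined by $A_\Phi$.

\begin{Lem}\label{stable}
After enlarging $\cO$, the lattice $V$ is stable under $\rho(T_p)$.
\end{Lem}

\begin{proof}
For $t\in T(\Q)$ the operator $\rho^p(t)\otimes\rho(t)$ is an automorphism of $\cV^p\otimes V$. Hence $\rho(t)$ multiplies the norm defined by $V$ by a constant, and it is a scalar multiple of an operator defined over $\cO[1/p]$. Every vector has a finite orbit under $T_p$, so the constant is $1$. For the same reason the scalar is algebraic over $\cO[1/p]$.

The group $T_p$ acts on $V_0\otimes\C_p$ through a finite quotient. If we enlarge $\cO$ so that this action is defined over $\cO$, then all the scalars lie in $\cO[1/p]$. So $\rho(T(\Q))$ preserves $V$. Finally, $T(\Q)$ is dense in $T_p$ and $\rho$ is smooth.
\end{proof}

Let $\widehat V$ be the $p$-adic completion of $V$, and define
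$$\Omega=\widehat V\,\widehat\otimes_\cO\,\C_p.$$
This is a unitary Banach representation of $T_p$. For every $\phi\in\omega^p$ the functional $v\mapsto\Theta(\phi\otimes v)$ is bounded on $V$, so it extends to $\Omega$.

\begin{Prop}\label{classical}
For every $\Phi$ there is an injection $\omega_{\Phi,\infty}\otimes\omega_{\Phi,p}\to\Omega$ such that the resulting map $\omega_\Phi\to\omega^p\otimes\Omega$ is compatible with $\Theta$. It carries the vectors fixed by $\omega_\mu(T(\R)\times T_p)$ into the eigenspace of $\chi_\mu^{-1}|_{T_p}$.
\end{Prop}

\begin{proof}
The lifts of $f_\Phi$ give compatible isomorphisms $\cV_\Phi/p^N\simeq\cV/p^N$. Over $\cO/p^N$ the endomorphism $[p^N]$ of $A_\Phi^\natural$ kills the vector subgroup, so it factors through $A_\Phi$. Hence $\cV_\Phi/p^N=\cV_\Phi^\natural/p^N$. These identifications commute with $\Theta$, with $T(\Q)$, and with the operators $U(w)$ away from $p$. They define a map $V_\Phi^\natural\to\widehat V$.

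We check that it is injective after extension of scalars to $\C_p$. Let $g$ be a section on $A_\Phi^\natural$ whose image is zero. Let $x=(x_n)$ be a sequence of $p$-power torsion points of $A_\Phi(\cO_{\C_p})$ with $px_{n+1}=x_n$, and choose lifts $\hat x_n\in A_\Phi^\natural(\cO_{\C_p})$. By construction $g$ vanishes at the point $\lim p^n\hat x_n$.

These points form a subgroup of $A_\Phi^\natural(\C_p)$ that maps onto the $p$-power torsion of $A_\Phi$. Those with $x_0=0$ form the image of the Hodge--Tate map, which spans the vector subgroup ([Ta], [Co]). So the subgroup is Zariski dense, and $g=0$.

Let $\phi_\infty$ be fixed by $\omega_\mu(T(\R))$. An element $t\in T(\Q)$ acts on $\phi_\infty\otimes\omega^p\otimes\omega_{\Phi,p}$ by $\chi_\mu(t^p)\rho^p(t)\otimes\omega_{\mu,p}(t)$, and on $\omega^p\otimes\Omega$ by $\rho^p(t)\otimes\rho(t)$. Since $\chi_\mu(t^p)\chi_\mu(t_p)=1$, we get $\omega_{\mu,p}(t)=\chi_\mu(t_p)\rho(t)$ on $\phi_\infty\otimes\omega_{\Phi,p}$. By density this holds for all $t\in T_p$.
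\end{proof}

\section{The moment map and the volume formula}\label{sec:moment}

\subsection{Notations}
Let $X_\Phi$ be the $p$-divisible group of the dual of $A_\Phi$. It is a formal group of dimension $d$ and height $2d$. By means of $\lambda_\Phi$, its Tate module is the lattice $\Lambda_\Phi^\perp\subset W_{\Phi,p}$ dual to $\Lambda_\Phi$, and we let $\cO_E$ act on $X_\Phi$ accordingly. For the self-dual Haar measure on $W_{\Phi,p}$ put
$$h_\Phi=\vol(\Lambda_\Phi^\perp)=[\Lambda_\Phi^\perp:\Lambda_\Phi]^{1/2}.$$

Let $\mathfrak t=p^{a_0}\{\xi\in\cO_E\otimes\Z_p:\bar\xi=-\xi\}$, where $a_0\ge0$ is so large that $\mathfrak t\Lambda_\Phi^\perp\subset\Lambda_\Phi$ for all $\Phi$. For $m\ge1$ put
$$T^{(m)}=\exp(2p^m\mathfrak t)\subset T_p.$$
Each $\xi\in\mathfrak t$ defines a homomorphism from $X_\Phi$ to its dual $X_\Phi^\vee=A_\Phi[p^\infty]$. Using the Weil pairing we define a function on $X_\Phi[p^m]$ by
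$$q_{m,\xi}(y)=e_{p^m}(y,\xi y).$$
It is multiplicative in $\xi$. Let $Z_{\Phi,m}\subset X_\Phi[p^m]$ be the closed subscheme where $q_{m,\xi}=1$ for all $\xi$. It is defined by $d$ equations. As before, we omit the index $\Phi_0$.

We pass to the universal cover, as in [SW], \S3. On $\cO$-algebras in which $p$ is nilpotent consider the functors
$$\sT X=\Hom(\Q_p/\Z_p,X),\qquad \tX=\varprojlim_{p}X=\sT X[1/p].$$
They extend to adic rings by taking limits. The functor $\tX$ is insensitive to nilpotent thickenings. The projection $\pi_n:\tX\to X$ to the $n$-th term has kernel $p^n\sT X$.

For $x\in\tX$ and $\xi\in\mathfrak t$ put
$$Q_\xi(x)=(\xi x)^\vee\circ x\in\Hom(\Q_p/\Z_p,\mu_{p^\infty})[1/p].$$
This is the moment map for the action of $T_p$. Let $Z\subset\tX$ be the subfunctor where all the $Q_\xi(x)$ are homomorphisms. The quasi-isogenies $f_\Phi$ show that {\sl $\tX$ and $Z$ do not depend on $\Phi$.} Only the subgroups $\sT X_\Phi\subset\tX$ do. By the definition of the Weil pairing,
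\begin{equation}\label{finite:level}
Z\cap p^{-n}\sT X_\Phi=\pi_{\Phi,n}^{-1}(Z_{\Phi,2n}).
\end{equation}

On the subgroup $W_{\Phi,p}\subset\tX(\cO_{\C_p})$ one has $Q_\xi(w)=\pm\langle w,\xi w\rangle$. In a basis of $W_\Phi$ this equals $\tr_{F_p/\Q_p}(\alpha\xi w\bar w)$, for some $\alpha\in E^\times$ with $\bar\alpha=-\alpha$. Since no prime above $p$ splits, these forms have no common zero except $0$. For the same reason
$$\Gamma_\Phi=\{w\in W_{\Phi,p}:\langle w,\xi w\rangle\in\Z_p\ \text{ for all }\xi\in\mathfrak t\}$$
is an $\cO_E$-lattice. It contains $\Lambda_\Phi^\perp$. For large $n$ one has $Z_{\Phi,2n}(\C_p)=\Gamma_\Phi/p^n\Lambda_\Phi^\perp$, and hence
\begin{equation}\label{generic:count}
h_\Phi\cdot\#Z_{\Phi,2n}(\C_p)=p^{2nd}\vol(\Gamma_\Phi).
\end{equation}

\subsection{Quasi-logarithms}
Let $D(G)$ be the covariant Dieudonn\'e crystal of a $p$-divisible group $G$. It is compatible with base change and with duality [BBM], and it has the Hodge filtration
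$$0\to\omega_{G^\vee}\to D(G)\to\Lie G\to0.$$
We use the theorem of Grothendieck and Messing ([Me], V.1.6): a homomorphism lifts along a nilpotent divided power thickening if and only if it respects the Hodge filtrations.

Let $\tX^\circ(B)$ be the group of those $x\in\tX(B)$ whose reduction modulo $p^2$ lies in $\sT X(B/p^2)$. The maps in the next lemma are the components of the quasi-logarithm of [SW].

\begin{Lem}\label{qlog}
There are natural additive maps $z_\tau:\tX^\circ(B)\to B$, for $\tau\in\Hom(E,\C)$, and an integer $b\ge0$, with the following properties for all $B$ and $\Phi$.
\begin{enumerate}
\item If $x\in\tX^\circ(B)\cap Z(B)$, then $z_\tau(x)z_{\bar\tau}(x)=0$ for all $\tau$.
\item If $z_\tau(x)=0$ for all $\tau\in\Phi$, then $p^bx\in\sT X_\Phi(B)$.
\item One has $p^b\sT X_\Phi\subset\tX^\circ$. For $\tau\in\Phi$ the map $z_\tau$ vanishes on this subgroup. For $\tau\notin\Phi$ it induces a non-zero $\tau$-linear map $p^b\Lambda_\Phi^\perp\to\cO_{\C_p}$.
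\end{enumerate}
\end{Lem}

\begin{proof}
Let $D=D(X)(\cO)$. The space $D[1/p]$ is a sum of one-dimensional eigenspaces for $E$, one for each $\tau$. Choose non-zero $\tau$-linear forms $\ell_\tau:D\to\cO$. The polarization pairs the eigenspaces of $\tau$ and $\bar\tau$. Hence the quadratic forms $y\mapsto(y,\xi y)$, for $\xi\in\mathfrak t$, have the same span over $\cO[1/p]$ as the products $\ell_\tau\ell_{\bar\tau}$. We scale the $\ell_\tau$ so that these products lie in the $\cO$-span of the forms $(y,\xi y)$.

The ideal $p^2B$ has nilpotent divided powers. For $x\in\tX^\circ(B)$ we evaluate the crystals on $B\to B/p^2$ and obtain a map
$$D(x):B=D(\Q_p/\Z_p)(B)\to D\otimes_\cO B.$$
Put $z(x)=D(x)(1)$ and $z_\tau=\ell_\tau\circ z$. Note that the Hodge submodule of $D(\Q_p/\Z_p)$ is everything, and that of $D(\mu_{p^\infty})$ is zero.

(1) If $Q_\xi(x)$ is a homomorphism over $B$, it respects the Hodge filtrations, so $D(Q_\xi(x))=0$. By duality this says that $(z(x),\xi z(x))=0$.

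(2) Choose $j$ so that $p^j$ times the identification $\tX=\tX_\Phi$ comes from an isogeny $g:X\to X_\Phi$ over $\cO/p^2$. Let $\beta:D\to\Lie X_\Phi$ be $D(g)$ followed by the projection. It is $\cO_E$-linear and its target has type $\Phi$. So for some $i$ one has $p^i\beta=\sum_{\tau\in\Phi}\ell_\tau u_\tau$ with $u_\tau\in\Lie X_\Phi$. If $z_\tau(x)=0$ for all $\tau\in\Phi$, then $p^igx$ respects the Hodge filtrations. Hence it lifts to $B$, which means that $p^{i+j}x\in\sT X_\Phi(B)$.

(3) Choose $b$ so that $p^b$ times the identification comes from an isogeny $g':X_\Phi\to X$ over $\cO/p^2$. For $x\in\sT X_\Phi(B)$, the element $z(p^bx)$ is the image under $D(g')$ of the element of $\omega_{X_\Phi^\vee}\otimes B$ attached to $x$ by the Hodge--Tate map. The module $\omega_{X_\Phi^\vee}$ is torsion-free of type $\bar\Phi$. By [Ta] the image of $\Lambda_\Phi^\perp$ spans it over $\C_p$. Since $D(g')$ is bijective after inverting $p$, the assertions follow.

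Both (2) and (3) persist when $b$ is increased, so one $b$ serves for all $\Phi$.
\end{proof}

\subsection{Boundedness and flatness}
Let $R\simeq\cO[[y_1,\dots,y_d]]$ be the coordinate ring of $X$, and let $I_m\subset R$ be the ideal of $X[p^m]$.

\begin{Prop}\label{bounded}
Let $S$ be a non-zero Artinian quotient of $\cO$.
\begin{enumerate}
\item There is an integer $c$ such that $Z\subset p^{-c}\sT X$ over $S$. Hence $Z_{2n}\subset X[p^{n+c}]$ over $S$ for $n\ge c$.
\item For $n>c$ the scheme $Z_{2n}\otimes S$ is flat over $S$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) For an $S$-algebra $B$, the kernel of $X(B)\to X(B/\varpi)$ is killed by a power of $p$ that depends only on $S$. So we may take $S=k$.

The ring $\mathcal A=\varprojlim_n\cO(Z_k\cap p^{-n}\sT X)$ is complete and adic, with the ideal of definition $(y_1,\dots,y_d)$. We must show that it is discrete. Suppose that it is not. Then its adic spectrum has an analytic point ([Hu], Prop.~3.6). This gives a complete algebraically closed valued field $C'\supset k$ and a non-zero point $x\in Z(\cO_{C'})$. The ring $\cO_{C'}$ is reduced of characteristic $p$, so $\sT\mu_{p^\infty}(\cO_{C'})=0$. Hence $Q_\xi(x)=0$ for all $\xi$.

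Let $C$ be an untilt of $C'$ of characteristic zero, and embed $\C_p$ in $C$ over $W(k)$. Then $\cO_C/\varpi\simeq\cO_{C'}/\varpi'$ as $k$-algebras, for some pseudo-uniformizer $\varpi'$. Therefore
$$\tX(\cO_{C'})=\tX(\cO_{C'}/\varpi')=\tX(\cO_C/\varpi)=\tX(\cO_C),$$
and the same holds for the universal cover of $\mu_{p^\infty}$. We obtain a non-zero $x\in\tX(\cO_C)$ with $Q_\xi(x)=0$ for all $\xi$. Multiplying by a power of $p$, we may assume that $x\in\tX^\circ(\cO_C)$.

Since $\cO_C$ is a domain, Lemma \ref{qlog}(1) gives a CM type $\Phi$ such that $z_\tau(x)=0$ for all $\tau\in\Phi$. By Lemma \ref{qlog}(2), $x$ lies in $W_{\Phi,p}$. But the forms $Q_\xi$ have no common non-trivial zero there. This is a contradiction.

(2) Let $\mathfrak f\subset R\otimes S$ be generated by lifts of the $d$ equations of $Z_{2n}$. By (1), $I_{2n-1}\subset\mathfrak f+I_{2n}$ in $R\otimes S$. Also $I_{2n}\subset\mathfrak mI_{2n-1}$, where $\mathfrak m$ is the maximal ideal. By Nakayama's lemma $I_{2n-1}\subset\mathfrak f$. So the finite scheme $Z_{2n}\otimes S$ is cut out by $d$ equations in $S[[y_1,\dots,y_d]]$. They form a regular sequence modulo $\varpi$, and flatness follows.
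\end{proof}

\subsection{The volume formula}
Let $S$ be as above. We call a subfunctor $Y\subset\tX_S$ {\sl measurable} if $Y=\pi_n^{-1}(Y_n)$ for some $n$ and some finite closed subscheme $Y_n\subset X_S$. Its volume is
$$\vol(Y)=h\,p^{-2nd}\,\frac{\len\cO(Y_n)}{\len S}.$$
This does not depend on $n$, because $[p]$ is finite flat of degree $p^{2d}$. We get the same notions if we use $X_\Phi$ and $h_\Phi$ in place of $X$ and $h$. Indeed, isogenies are finite flat, the $f_\Phi$ respect the polarizations, and $h_\Phi^2$ is the $p$-part of $\deg\lambda_\Phi$.

Finitely many functions on $Y$, and finitely many relations among them, descend to $Y_n$ for large $n$. So the zero locus of a function is measurable. If $ww'=0$ on $Y$, then the ideal generated by $w$ is a quotient of $\cO(Y_n)/w'$. Hence
\begin{equation}\label{bezout}
\vol(Y)\le\vol(Y\cap\{w=0\})+\vol(Y\cap\{w'=0\}).
\end{equation}

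By Proposition \ref{bounded}, $Z_S$ is measurable and $\vol(Z_S)=\vol(Z_k)$.

\begin{Thm}\label{volume}
$\displaystyle\vol(Z_k)=\sum_\Phi\vol(\Gamma_\Phi)$, where $\Phi$ runs over all CM types of $E$.
\end{Thm}

\begin{proof}
We compute over $S=\cO/p^N$ and let $N$ tend to infinity.

Write $\Gamma_\Phi=\alpha_\Phi^{-1}\Lambda_\Phi^\perp$ with $\alpha_\Phi\in\cO_E\otimes\Z_p$, and put $Z^\Phi=\alpha_\Phi^{-1}\sT X_\Phi$. This is the inverse image under $\pi_{\Phi,n}$ of the finite flat group scheme $G_n=X_\Phi[p^n\alpha_\Phi]$. For large $n$ the schemes $G_n$ and $Z_{\Phi,2n}$ have the same generic fibre, so $G_n\subset Z_{\Phi,2n}$. Thus $Z^\Phi$ is a measurable subfunctor of $Z$, of volume $\vol(\Gamma_\Phi)$.

By Proposition \ref{bounded} for the ring $\cO/p^2$, there is an integer $c$, independent of $N$, such that $p^cZ\subset\tX^\circ$. We take it so large that $p^cZ^\Phi\subset p^b\sT X_\Phi$ for all $\Phi$. Define functions on $Z$ by $w_\tau(x)=z_\tau(p^cx)$.

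{\sl The upper bound.} By Lemma \ref{qlog}(1), $w_\tau w_{\bar\tau}=0$. We apply (\ref{bezout}) $d$ times, and then Lemma \ref{qlog}(2). For a fixed large $n\ge b+c$ this gives
$$\vol(Z_S)\le\sum_\Phi\vol\bigl(Z_S\cap\{w_\tau=0:\tau\in\Phi\}\bigr)\le\sum_\Phi\vol(Z_S\cap p^{-n}\sT X_\Phi).$$
By (\ref{finite:level}) the term of $\Phi$ in the last sum is
$$h_\Phi\,p^{-2nd}\,\frac{\len\bigl(\cO(Z_{\Phi,2n})/p^N\bigr)}{\len(\cO/p^N)}.$$
As $N\to\infty$ the fraction tends to the rank of the finite $\cO$-module $\cO(Z_{\Phi,2n})$. The generic fibre is \'etale, so this rank is $\#Z_{\Phi,2n}(\C_p)$. By (\ref{generic:count}) the term tends to $\vol(\Gamma_\Phi)$.

{\sl The lower bound.} Put $u_\Phi=\prod_{\tau\notin\Phi}w_\tau$. By Lemma \ref{qlog}(3) it vanishes on $Z^{\Phi'}$ for every $\Phi'\ne\Phi$. So the image of $\cO(Z_S)$ in $\prod_\Phi\cO(Z_S^\Phi)$ contains $\prod_\Phi u_\Phi\cO(Z_S^\Phi)$. Descending to a finite level, we obtain
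$$\vol(Z_S)\ge\sum_\Phi\Bigl(\vol(\Gamma_\Phi)-\vol(Z_S^\Phi\cap\{u_\Phi=0\})\Bigr).$$
It remains to show that the subtracted terms tend to zero.

For a given $N$, the function $u_\Phi$ on $Z_S^\Phi$ descends to $G_n\otimes S$ for some $n$. Lift it to $\tilde u\in\cO(G_n)$. Since $k$ is infinite, we can add a constant in $p^N\cO$ so that $\val\tilde u(y)\le N$ for all $y\in G_n(\C_p)$. Then $\val\tilde u(y)\le\val u_\Phi(x)$ for every $x\in\Gamma_\Phi$ above $y$. The $\cO$-module $\cO(G_n)$ is free, and the determinant of $\tilde u$ on it is $\prod_y\tilde u(y)$. Hence
$$\len\cO(G_n)/(p^N,\tilde u)\le\len\cO(G_n)/\tilde u=\len(\cO/p)\sum_y\val\tilde u(y).$$
It follows that
$$\vol(Z_S^\Phi\cap\{u_\Phi=0\})\le\frac1N\int_{\Gamma_\Phi}\val u_\Phi(x)\,dx.$$
By Lemma \ref{qlog}(3), $\val w_\tau(x)$ differs by a constant from the valuation of the component of $x$ at the prime below $\tau$. So the integral is finite, and it does not depend on $N$. This completes the proof.
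\end{proof}

\section{The local restriction theorem}

\subsection{Invariants of congruence subgroups}
The next lemma holds for every $\Phi$. The action of $T^{(m)}$ on $\omega_{\Phi,p}$ is the same for any two choices of $\mu$, once $m$ is large.

\begin{Lem}\label{multiplication}
\begin{enumerate}
\item The module $V_m$ is free of rank $h$ over $R/I_m$. For $\Bbbk=k$ or $\C_p$ and $j\le m$, the space $V_j\otimes\Bbbk$ is the annihilator of $I_j$ in $V_m\otimes\Bbbk$.
\item For large $m$, the element $\exp(2p^m\xi)$ acts on $V_m$ as multiplication by $q_{m,\xi}^{\pm1}$, with a fixed sign.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The group scheme $A[p^m]$ acts on $H^0(A,[p^m]^*\cF)$ by translations. By Cartier duality its group algebra is $R/I_m$. As a module over this ring,
$$H^0(A,[p^m]^*\cF)=H^0(A,\cF\otimes[p^m]_*\cO_A)\simeq H^0(A\times X[p^m],\cF\otimes\mathcal P).$$
The bundle $\cF\otimes\mathcal P$ is ample on the fibres over $X[p^m]$, so the module is free. Hence so is its direct summand $V_m$. The rank is $\dim V_0\otimes\C=h$. The second assertion is descent along $[p^{m-j}]$.

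(2) It is enough to check this over $\C$. The space $V_m\otimes\C$ is the sum of the eigenspaces $U(w)V_0\otimes\C$ for $\Lambda$, where $w$ runs over $p^{-m}\Lambda^\perp/\Lambda^\perp=X[p^m](\C)$. Take $m$ so large that $t=\exp(2p^m\xi)$ acts trivially on $V_0$. Since $tw-w\in\Lambda$, for $v\in V_0$ we have
$$\rho(t)U(w)v=U(tw)v=\psi\bigl(-\tfrac12\langle w,tw-w\rangle\bigr)U(w)v.$$
Now
$$\tfrac12\langle w,tw-w\rangle=p^m\langle w,\xi w\rangle+\sum_{j\ge2}\frac{2^{j-1}p^{(j-2)m}}{j!}\langle p^mw,\xi^jp^mw\rangle.$$
Every term of the last sum lies in $\Z_p$, also for $p=2$. Finally, $\psi(-p^m\langle w,\xi w\rangle)=q_{m,\xi}(w)^{\pm1}$.
\end{proof}

\begin{Prop}\label{invariants}
There is an integer $c$ such that for all large $n$
$$(V\otimes k)^{T^{(2n)}}\subset V_{n+c}\otimes k$$
and
$$\dim_k(V\otimes k)^{T^{(2n)}}=h\cdot\dim_k\cO(Z_{2n}\otimes k)=\sum_\Phi\dim\omega_{\Phi,p}^{T^{(2n)}}=r\,[T_p:T^{(2n)}].$$
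\end{Prop}

\begin{proof}
We treat together the case $\Bbbk=k$, $\Phi=\Phi_0$, and the case $\Bbbk=\C_p$ with any $\Phi$. In both cases there is an integer $c$ such that $Z_{2j}\subset X[p^{j+c}]$ over $\Bbbk$ for all large $j$. For $k$ this is Proposition \ref{bounded}, and for $\C_p$ it holds because $\Gamma_\Phi$ is a lattice.

By Lemma \ref{multiplication}, the space of invariants of $T^{(2j)}$ in $V_{2j}\otimes\Bbbk$ is the annihilator of the ideal of $Z_{2j}$. So it lies in $V_{j+c}\otimes\Bbbk$. The algebra of a finite group scheme over a field is self-injective, so this annihilator has dimension $h\cdot\dim\cO(Z_{2j}\otimes\Bbbk)$.

Let $n\ge c+2$ be large, and let $v\in V\otimes\Bbbk$ be fixed by $T^{(2n)}$. Let $j\ge n$ be minimal with $v\in V_{2j}\otimes\Bbbk$. Then $v$ is fixed by $T^{(2j)}$, so it lies in $V_{j+c}\otimes\Bbbk\subset V_{2j-2}\otimes\Bbbk$. By minimality $j=n$. This proves the inclusion and the first equality.

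The dimension that we have found is $p^{2nd}\vol(Z_k)$ for $\Bbbk=k$. By (\ref{generic:count}) it is $p^{2nd}\vol(\Gamma_\Phi)$ for $\Bbbk=\C_p$. So the second equality is Theorem \ref{volume}.

By Theorem \ref{dichotomy}, the sum of the Weil representations of the $2^s$ skew-Hermitian lines over $E_p$ is the smooth regular representation of $T_p$. The last equality now follows from Lemma \ref{signs}.
\end{proof}

\subsection{Freeness}
Let $M=\Hom_\cO(V,\cO)$. It is a pseudocompact module over $\cO[[T_p]]$, and its continuous dual is $\widehat V$. Let $\mathfrak a_m$ be the ideal generated by the elements $t-1$, $t\in T^{(m)}$.

\begin{Prop}\label{free}
For large $n_0$, the module $M$ is free over $\cO[[T^{(2n_0)}]]$, of rank $r\,[T_p:T^{(2n_0)}]$.
\end{Prop}

\begin{proof}
The space $M/(\varpi,\mathfrak a_{2n})M$ is dual to $(V\otimes k)^{T^{(2n)}}$. So it has dimension $r\,[T_p:T^{(2n)}]$ for $n\ge n_0$. By the topological Nakayama lemma, $M$ is a quotient of a free module of the stated rank. By comparing dimensions we see that the quotient map is bijective modulo $(\varpi,\mathfrak a_{2n})$ for every $n\ge n_0$. Hence it is bijective modulo $\varpi$. Since $M$ has no $\varpi$-torsion, the kernel is zero modulo $\varpi$, and hence zero.
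\end{proof}

To pass from an open subgroup to $T_p$ we need a standard piece of algebra.

\begin{Lem}\label{QS}
Finitely generated projective modules over $B_d=\cO[[x_1,\dots,x_d]][1/p]$ are free.
\end{Lem}

\begin{proof}
They are stably free, because $B_d$ is a localization of a regular local ring. So it is enough to show that every unimodular row $(g_1,\dots,g_l)$ is equivalent under $GL_l$ to $(1,0,\dots,0)$. We use induction on $d$.

After a change of variables, Weierstrass preparation and division make all the $g_i$ polynomials in $x_d$, with $g_1$ distinguished. The row is unimodular over $B_{d-1}[x_d]$, because $B_{d-1}[x_d]/g_1=B_d/g_1$. A unimodular row over a polynomial ring over a domain is equivalent to its value at $0$ if it has a monic entry ([La], XXI, Theorem 3.4). This reduces the claim to $B_{d-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main:local}}
Write $T_p=\Delta\times T'$, with $\Delta$ finite and $T'\simeq\Z_p^d$. We assume that $\cO$ contains the values of the characters of $\Delta$. By Proposition \ref{free}, $M$ is a maximal Cohen--Macaulay module over the regular local ring $\cO[[T']]$. So it is free over this ring, of rank $r|\Delta|$.

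For a character $\epsilon$ of $\Delta$, the $\epsilon$-eigenspace of $M[1/p]$ is projective over $\cO[[T']][1/p]$. By Lemma \ref{QS} it is free, of some rank $r_\epsilon$, and $\sum_\epsilon r_\epsilon=r|\Delta|$. We claim that all the $r_\epsilon$ are equal. This gives $M[1/p]\simeq\cO[[T_p]][1/p]^r$, and the theorem follows by duality.

By Lemma \ref{multiplication}(1), $M$ is also a free $R$-module of rank $h$, and $M/I_mM$ is dual to $V_m$. The group $\Delta$ acts faithfully on the domain $R$, and it acts semilinearly on $M$. Given characters $\epsilon$ and $\epsilon'$, Galois theory provides an element $g\in R$, not divisible by $\varpi$, on which $\Delta$ acts by $\epsilon'/\epsilon$. Put $e_\epsilon=\sum_{\gamma\in\Delta}\epsilon(\gamma)^{-1}\gamma$. Then $e_{\epsilon'}g=ge_\epsilon$ on $M$.

Fix $N$, let $n$ be large, and let $J\subset R$ be the ideal of $Z_{2n}$. By Lemma \ref{multiplication}(2) there is a surjection
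$$\overline M:=M/(p^N,\mathfrak a_{2n})M\longrightarrow M/(p^N,J)M.$$
Both sides are free over $\cO/p^N$, by Propositions \ref{free} and \ref{bounded}. They have the same rank, by Proposition \ref{invariants}. So the map is bijective, and $g$ acts on $\overline M$.

The kernel of $g$ on $\overline M$ has the same length as its cokernel. This length is at most
$$h\cdot\len(\cO/p^N)\cdot\dim_kR/(\varpi,g,I_{n+c})=O(p^{2n(d-1)}).$$
Here we used that $X_k$ has slope $1/2$, so that $X_k[p^{n+c}]$ is killed by the $(2n+O(1))$-th power of Frobenius. Therefore
$$\len(e_{\epsilon'}\overline M)\ge\len(e_\epsilon\overline M)-O(p^{2n(d-1)}).$$

On the free $\cO$-module $M/\mathfrak a_{2n}M$ the operator $e_\epsilon$ has rank $r_\epsilon[T':T^{(2n)}]$. Its non-zero elementary divisors divide $|\Delta|$, because $e_\epsilon^2=|\Delta|e_\epsilon$. Hence
$$r_\epsilon\Bigl(1-\frac{\val|\Delta|}N\Bigr)\le\frac{\len(e_\epsilon\overline M)}{[T':T^{(2n)}]\len(\cO/p^N)}\le r_\epsilon,$$
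and similarly for $\epsilon'$. The index $[T':T^{(2n)}]$ is a constant multiple of $p^{2nd}$. Letting first $n$ and then $N$ tend to infinity, we obtain $r_{\epsilon'}\ge r_\epsilon$. By symmetry the ranks are equal. \qed

\begin{Remark}
If $p$ does not divide $|\Delta|$, the eigenspaces of $M$ itself are direct summands, hence free. In this case $\widehat V\simeq C(T_p,\cO)^r$, and $V\otimes k$ is a sum of $r$ copies of the smooth regular representation.
\end{Remark}

\section{Theta lifts to $U(n)$}

Let $U_n$ be the unitary group of $W_{\Phi_0}^n$, viewed over $\Q$. The character $\mu_0$ defines its Weil representation. The corresponding lattice of theta functions on $A^n$ is $V^{\otimes n}$.

As in Lemma \ref{stable}, each element of $U_n(\Q)$ multiplies the norm on $V^{\otimes n}\otimes\C_p$ by a constant. By weak approximation the same is true for $U_n(\Q_p)$. This group is generated by its compact subgroups, so the constant is $1$. Hence $U_n(\Q_p)$ acts unitarily on $\Omega^{\widehat\otimes n}$.

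For a continuous character $\eta$ of the centre $T_p$, we define the $p$-adic theta lift $\Pi_n(\eta)$ to be the $\eta$-eigenspace in $\Omega^{\widehat\otimes n}$. By Theorem \ref{main:local}, the restriction of $\Omega^{\widehat\otimes n}$ to $T_p^n$ is a sum of $r^n$ copies of $C(T_p^n,\C_p)$. Taking eigenspaces for the diagonal gives the following statement.

\begin{Cor}
For every $\eta$, the restriction of $\Pi_n(\eta)$ to $T_p^{n-1}\times\{1\}$ is a sum of $r^n$ copies of $C(T_p^{n-1},\C_p)$. In particular, for the Gross--Prasad pair $U_2\supset U_1$ and any continuous characters $\eta$ and $\chi$,
$$\dim\Hom_{U_1(\Q_p)}(\chi,\Pi_2(\eta))=4^{d-s}.$$
\end{Cor}

\begin{Remark}
Let $s=1$ and $n=4$. The group $U_4(\Q_p)$ is quasi-split, and it contains $Sp_4(F_p)$ and its inner form. The restrictions to these subgroups of the smooth theta lifts from $U_1$ are the isometry versions of the $\theta_{10}$ lifts of [GS]. They are contained in the spaces $\Pi_4(\eta)$ with $\eta$ smooth. So they belong to a $p$-adic family that is defined, and non-zero, over the whole space of characters of $T_p$.
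\end{Remark}

\section{The main global theorem}

In this section we prove Theorem \ref{main:global}. We fix an isomorphism $\iota:C(T_p,\C_p^r)\to\Omega$ as in Theorem \ref{main:local}. It is chosen once, for all tame types.

\subsection{Test vectors}
Let $\kappa$ be the tame type of a locally admissible character. We define a vector $\phi_\kappa=\otimes\phi_v$ in the $\kappa^{-1}$-eigenspace of $\rho^p|_{K^p}$.

At a non-split place the eigenspace is a line, by Theorem \ref{dichotomy}, and $\phi_v$ is a vector that spans it. At a split place, $E_v^1=F_v^\times$ acts on the Schwartz space $\mathcal S(F_v)$ by
\begin{equation}\label{split:model}
\omega_{\mu,v}(t)\phi(x)=\mu_w(t)|t|^{1/2}\phi(tx),
\end{equation}
where $w$ is one of the places above $v$. The restriction of $\mu_w$ to $\cO_v^\times$ is determined by $\kappa$. If it is trivial, let $\phi_v$ be the characteristic function of $\cO_v$. Otherwise let $\phi_v$ be $\mu_w^{-1}$ on $\cO_v^\times$ and zero elsewhere.

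In both split cases the translates of $\phi_v$ by the powers of a uniformizer form a basis of the eigenspace. In all cases the integral $I_v$ is $L(\frac12,\mu_v)$ times a non-zero constant that depends only on $\kappa$. For the unramified split case this is the identity
$$\sum_{i\in\Z}z^iq^{-|i|/2}=\frac{1-q^{-1}}{(1-zq^{-1/2})(1-z^{-1}q^{-1/2})}.$$
In the other cases both $I_v$ and $L(\frac12,\mu_v)$ depend only on $\kappa$.

Let $\mu$ be locally admissible, of tame type $\kappa$ and CM type $\Phi$. The vectors of $\omega_{\Phi,\infty}\otimes\omega_{\Phi,p}$ fixed by $\omega_\mu(T(\R)\times T_p)$ form a line. Let $v_\mu$ be a vector of Hermitian norm one on this line. Theorem \ref{rallis} gives
\begin{equation}\label{abs:square}
|P_\mu(\phi_\kappa\otimes v_\mu)|^2=C'_\Phi C_\kappa\,L^{(p)}(\tfrac12,\mu),
\end{equation}
with non-zero constants that depend only on their indices.

\subsection{The square of the period}
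Let $\sigma_\Phi$ be the conjugation of $W_\Phi$ with respect to a basis vector. It changes the sign of the symplectic form. Composing the induced automorphism of the Heisenberg group with complex conjugation of theta functions, we obtain an antiunitary operator
$$j_\Phi=j_{\Phi,\infty}\otimes j_\Phi^p\otimes j_{\Phi,p}$$
on $\omega_\Phi$, such that $j_\Phi U(w)j_\Phi^{-1}=U(\sigma_\Phi w)$ and $\Theta\circ j_\Phi=\overline\Theta$.

By Schur's lemma, $j_\Phi\omega_\mu(t)j_\Phi^{-1}=\nu(t)\omega_\mu(t^{-1})$ for a character $\nu$ of $T(\Q)\backslash T(\A)$. At a split place, $j_\Phi$ is complex conjugation followed by a Fourier transform, so (\ref{split:model}) shows that $\nu_v=1$. The Hecke character $\nu_E$ is then trivial at a set of places of density one, and hence $\nu=1$. It follows that
\begin{equation}\label{conjugate}
P_\mu(j_\Phi\phi)=\overline{P_\mu(\phi)}.
\end{equation}

The operator $j_{\Phi,\infty}\otimes j_{\Phi,p}$ preserves the line of $v_\mu$. We multiply $v_\mu$ by a complex number of modulus one so that it becomes fixed. This choice involves only $\mu_\infty$ and $\mu_p$.

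The operator $j_{\Phi_0}^p$ preserves the $\kappa^{-1}$-eigenspace in $\omega^p$. This eigenspace is a free module of rank one over a ring of Laurent polynomials, with one variable for each split place. Both $\phi_\kappa$ and $j_{\Phi_0}^p\phi_\kappa$ generate it. The units of the ring are monomials, so
$$j_{\Phi_0}^p\phi_\kappa=a_\kappa\,\rho^p(t_\kappa)\phi_\kappa,\qquad a_\kappa\in\C^\times,\quad t_\kappa\in T(\A_f^p).$$
Over $\A_f^p$ the maps $\sigma_\Phi$ and $\sigma_{\Phi_0}$ differ by an element $t_\Phi\in T(\A_f^p)$. Hence $j_\Phi^p=a_\Phi\rho^p(t_\Phi)j_{\Phi_0}^p$ with $a_\Phi\in\C^\times$.

Now $P_\mu\circ\rho^p(t)=\chi_\mu(t)^{-1}P_\mu$. So (\ref{conjugate}) gives
$$\overline{P_\mu(\phi_\kappa\otimes v_\mu)}=a_\Phi a_\kappa\,\chi_\mu(t_\Phi t_\kappa)^{-1}P_\mu(\phi_\kappa\otimes v_\mu).$$
Together with (\ref{abs:square}) we obtain
\begin{equation}\label{square}
P_\mu(\phi_\kappa\otimes v_\mu)^2=b_\Phi^2\,b_\kappa^2\,\chi_\mu(t_\Phi t_\kappa)\,L^{(p)}(\tfrac12,\mu),
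\end{equation}
where $b_\Phi$ and $b_\kappa$ are square roots of $C'_\Phi/a_\Phi$ and $C_\kappa/a_\kappa$.

\subsection{The measure}
Let $t_1,\dots,t_l\in T(\A_f^p)$ represent the finite group $T(\Q)\backslash T(\A_f)/K^pT_p$. For a continuous function $f$ on $T(\Q)\backslash T(\A_f)$, define $f_i\in C(T_p,\C_p)$ by $f_i(t)=f(t_it^{-1})$. We define $\int f\,dL_{p,\kappa}\in\C_p^r$ by requiring that
$$x\cdot\int f\,dL_{p,\kappa}=\frac1{l\,b_\kappa}\sum_{i=1}^l\Theta\bigl(\rho^p(t_i)\phi_\kappa\otimes\iota(f_i\,x)\bigr)\qquad\text{for all }x\in\C_p^r.$$
The functionals $\Theta(\rho^p(t_i)\phi_\kappa\otimes\cdot)$ are bounded on $\Omega$, so $L_{p,\kappa}$ is a bounded measure.

By Proposition \ref{classical}, $v_\mu$ is a non-zero vector of $\Omega$ on which $T_p$ acts by $\chi_\mu^{-1}$. Hence
$$v_\mu=b_\Phi\,\iota\bigl(\chi_\mu^{-1}|_{T_p}\cdot\delta(\mu)\bigr)$$
for a unique non-zero $\delta(\mu)\in\C_p^r$. This vector depends only on $\mu_\infty$ and $\mu_p$.

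For $f=\chi_\mu$ one has $f_i=\chi_\mu(t_i)\chi_\mu^{-1}|_{T_p}$. The embedding of Proposition \ref{classical} is compatible with $\Theta$, so
$$b_\Phi b_\kappa\;\delta(\mu)\cdot\int\chi_\mu\,dL_{p,\kappa}
=\frac1l\sum_{i=1}^l\chi_\mu(t_i)\,\Theta\bigl(\rho^p(t_i)\phi_\kappa\otimes v_\mu\bigr)=P_\mu(\phi_\kappa\otimes v_\mu).$$
The last equality holds because $\phi_\kappa\otimes v_\mu$ is fixed by $\omega_\mu(T(\R)K^pT_p)$. Theorem \ref{main:global} now follows from (\ref{square}). \qed

\section{Non-vanishing of central values}

We prove Theorem \ref{main:nonvanishing}. Let $\mu$ have weight one. At every non-split place $v\nmid p$, including the real ones, Theorem \ref{dichotomy} selects the skew-Hermitian line for which $\omega_{\mu,v}$ has an invariant vector. For almost all $v$ it is the unramified one. There is a non-split place above $p$ at which we impose no condition, so these local lines come from a global line.

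This line is $H_1(A(\C),\Q)$ for a suitably polarized abelian variety $A$, whose CM type is given by its signs at the real places. We use this $A$ in the constructions above, with $\mu_0=\mu$ and the trivial tame type. The vector $\phi_1$ is defined as in Section 7.

Consider the functional $\theta(v)=\Theta(\phi_1\otimes v)$ on $V\otimes\C_p$. It is not zero. Otherwise, for $v\neq0$, the non-zero theta function $\phi_1\otimes v$ would vanish at all the $p$-power torsion points of $A$, and these are Zariski dense. The functional $\theta$ is a finite $\C_p$-linear combination of elements of $M$. So we can scale it to be integral, with non-zero reduction $\bar\theta\in M/\varpi M$.

Let $c$ be as in Proposition \ref{invariants}. Let $N_n$ be the number of characters of $T_p$ that have an eigenvector $v\in V_{n+c}\otimes\C_p$ with $\theta(v)\ne0$. It equals the dimension of the span of the $T_p$-translates of $\theta|_{V_{n+c}}$. This dimension cannot increase under reduction, nor under restriction to the subspace $(V\otimes k)^{T^{(2n)}}$. Hence $N_n$ is at least the dimension of the image of $k[[T^{(2n_0)}]]\,\bar\theta$ in $M/(\varpi,\mathfrak a_{2n})M$.

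By Proposition \ref{free}, $M/\varpi M$ is free over $k[[T^{(2n_0)}]]=k[[x_1,\dots,x_d]]$. Let $g$ be a non-zero coordinate of $\bar\theta$, and put $Q=p^{2(n-n_0)}$. The ideal $\mathfrak a_{2n}$ is generated by $x_1^Q,\dots,x_d^Q$ modulo $\varpi$. Therefore
$$N_n\ge Q^d-\dim_kk[[x_1,\dots,x_d]]/(g,x_1^Q,\dots,x_d^Q)=Q^d-O(Q^{d-1}).$$

Put $m=2n+2c$. The functions $q_{m,\xi}$ are equal to $1$ on $X[p^{n+c}]$. By Lemma \ref{multiplication}, the group $T^{(m)}$ acts trivially on $V_{n+c}$. Let $v$ be one of the $N_n$ eigenvectors, with character $\chi_p^{-1}$. Then
$$t\mapsto\Theta\bigl(\omega_\mu(t)(\phi_1\otimes v)\bigr)$$
is a non-zero function on the finite group $T(\Q)\backslash T(\A_f)/K^pT^{(m)}$. So its integral against some character $\chi$ of this group is non-zero, and necessarily $\chi|_{T_p}=\chi_p$. This integral is $P_{\mu\chi_E}(\phi_1\otimes v)$. The character $\mu\chi_E$ is locally admissible, and (\ref{abs:square}) gives $L(\frac12,\mu\chi_E)\ne0$.

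We have found at least $N_n\gg p^{md}$ such characters, and the group has order $O(p^{md})$. This proves the theorem for large even $m$. The case of odd $m$ follows, because $[T^{(m-1)}:T^{(m)}]=p^d$. \qed

\end{document}
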